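\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\val}{val}

\title[Dimensions of simple modules]
{Dimensions of simple modules and Robinson--Schensted shapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Lusztig \cite{L} proposed a formula for the characters of the simple
modules of a reductive group in characteristic $p$. It is correct once
$p$ exceeds a very large bound depending on the root system (see
\cite{AJS,F}). However, Williamson \cite{W} showed that for $GL_n$ it
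fails at primes which grow exponentially with $n$. There is a corrected
formula involving the $p$-canonical basis \cite{RW}. Both formulas
involve heavy cancellation, and neither displays even the order of
magnitude of the dimension of a simple module.

The failure of Lusztig's formula is measured by decomposition numbers for
perverse sheaves. Vilonen and Williamson \cite{VW} bounded such numbers
by multiplicities in characteristic cycles, which do not depend on $p$.
These multiplicities are hard to compute, and so two questions remain.
How large is a simple module? How far from the truth can Lusztig's
prediction be?

We address both questions for $GL_n$, in every characteristic. To a
highest weight we attach a number $\Psi$, given by a product formula. It
resembles Weyl's dimension formula, with exponents read off from
Robinson--Schensted shapes. Let $\nu=n(n-1)/2$. We prove that the
dimension of a restricted simple module lies between $2^{-\nu}\Psi$ and
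$(8n)^{\nu}\Psi$. Thus $\Psi$ gives the dimension up to an explicit
factor independent of $p$, while the dimensions themselves range from $1$
to $p^\nu$. For weights of size $O(p)$ the factor improves to $C^\nu$
with $C$ independent of $n$ as well. Lusztig's prediction obeys the same
bounds, and so is correct up to such a factor for every $p\ge n$.

As in \cite{VW}, the proof rests on a positive invariant which is
insensitive to the characteristic. The dimension of a module is a value
of a polynomial with non-negative coefficients. For a simple module these
coefficients are sensitive to torsion, but we show that the Newton
polytope is not, and we compute it.

The closest earlier result is due to Bezrukavnikov and Losev \cite{BL}.
For any type, a fixed regular rational central character and $p\gg0$,
they express the degree in $p$ of the dimension polynomials of \cite{BMR}
in terms of two-sided cells. The prototype in characteristic zero is
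Joseph's theory of Goldie rank polynomials \cite{Jo}. Our estimate treats
all weights and all primes at once. Lower bounds for all $p$ have
previously been obtained by counting weights, as in \cite{GLT}.

Our tools are the theorem of Brundan and Kleshchev \cite{BK} on
translation functors, a modular version of Gelfand--Tsetlin characters
(compare \cite{BK2}), and the elimination procedure familiar from total
positivity (compare \cite{BFZ}). The device of deleting empty runners
from an abacus goes back to James and Mathas \cite{JM}.

Our results are estimates, and are restricted to type $A$. The factor
$n^\nu$ cannot be dropped (see \S\ref{sec:sharp}), and we have not found
a refinement of $\Psi$ which absorbs it. In particular the estimate says
little about a general restricted weight when $p$ is comparable to $n$.

The results are stated in section 2 and proved in section 3. Section 4
contains examples.

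\section{Statement of the theorems}\label{sec:statement}

Fix $n\ge2$ and an algebraically closed field of characteristic $p>0$.
Let $X_n$ be the set of sequences of integers $x=(x_1>\dots>x_n)$. Write
$V(x)$ and $L(x)$ for the Weyl module and the simple module of $GL_n$
with highest weight $\lambda$, where $\lambda_i=x_i-(n-i)$. Thus
\[
\dim V(x)=\prod_{i<j}\frac{x_i-x_j}{j-i}.
\]
We call $x$ \emph{restricted} if $x_i-x_{i+1}\le p$ for all $i$. To any
$x\in X_n$ we attach the following data.

\begin{enumerate}
\item[i)] Enumerate the set $S=\{x_1,\dots,x_n\}+p\Z$ as
$\dots<s_0<s_1<\cdots$. Then $s_{j+r}=s_j+p$, where $r\le n$ is the
number of distinct residues of the $x_i$. Define $\bar x\in X_n$ by
$x_i=s_{\bar x_i}$. In other words, $\bar x$ is obtained by deleting the
empty runners from the $p$-abacus of $x$.

\item[ii)] An \emph{arc} is an interval of integers $I=[u,v]$ of length
$|I|=v-u<p$, considered up to translation by $p\Z$. For $i=1,\dots,n$ in
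turn, write down the element of $I$ congruent to $x_i$ modulo $p$, if
there is one. Let $\mu$ be the Robinson--Schensted shape of the resulting
word, so that $\mu_1$ is the length of its longest weakly increasing
subword. Put
\[
a(I)=\sum_j (j-1)\mu_j .
\]

\item[iii)] A \emph{dissection} is constructed as follows. Begin with an
arc $[s_j,s_{j+r-1}]$, the \emph{root}. Then repeatedly cut an arc
$[s_i,s_l]$ into two arcs $[s_i,s_m]$ and $[s_{m+1},s_l]$, until only
points remain. The dissection $\T$ is the set of all arcs of positive
length which appear. For $I\in\T$ let $I^+$ be the arc from which $I$ was
cut. If $I$ is the root we put $|I^+|=p$.
\end{enumerate}

Now define
\[
\Psi_\T(x)=\Bigl(\frac pr\Bigr)^{\nu}
\prod_{I\in\T}\Bigl(\frac{|I|}{|I^+|}\Bigr)^{a(I)},
\qquad
\Psi(x)=\min_\T\Psi_\T(x).
\]
The minimum can be computed by a recursion over the $r^2$ arcs with
endpoints in $S$. Our main result is:

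\begin{thm}\label{thm:main}
For every prime $p$ and every $x\in X_n$,
\[
2^{-\nu}\,\Psi(x)\;\le\;\dim L(x)\;\le\;8^{\nu}\dim V(\bar x)\,\Psi(x).
\]
\end{thm}

If $x$ is restricted then $\bar x_i-\bar x_{i+1}\le r$, and so
$\dim V(\bar x)\le r^\nu\le n^\nu$. If $x_1-x_n\le Kp$ for an integer
$K$, then $\bar x_1-\bar x_n\le Kn$, and so
\[
\dim V(\bar x)\le K^\nu\prod_{j=1}^{n-1}\frac{n^j}{j!}
\le K^\nu e^{n(n-1)}\le(8K)^\nu .
\]
Hence:

\begin{cor}
If $x$ is restricted then $2^{-\nu}\le\dim L(x)/\Psi(x)\le(8n)^\nu$. If
$x_1-x_n\le Kp$ for an integer $K$ then
$2^{-\nu}\le\dim L(x)/\Psi(x)\le(64K)^\nu$.
\end{cor}

By Steinberg's theorems, this gives the dimension of every irreducible
representation of $SL_n(\mathbb F_{p^f})$ in characteristic $p$ up to a
factor $(16n)^{f\nu}$.

Suppose that $p\ge n$ and that $x$ is restricted. Let $\chi(x)$ be the
virtual character which Lusztig's formula predicts for $L(x)$. (For
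singular $x$ this is obtained by translation onto the walls.)

\begin{thm}\label{thm:lusztig}
The bounds of Theorem \ref{thm:main} also hold for $\dim\chi(x)$. Hence
$\dim\chi(x)$ and $\dim L(x)$ differ by a factor of at most $(16n)^\nu$,
and of at most $(128K)^\nu$ if $x_1-x_n\le Kp$ for an integer $K$.
\end{thm}

Both theorems follow from an exact statement. Take variables $\gamma_b$
for $b\in\Z/p$, which we call \emph{gaps}. Define $\xi_b$ for $b\in\Z$ by
$\xi_0=0$ and $\xi_{b+1}-\xi_b=\gamma_b$. Put
\[
D(V(x))=\prod_{i<j}(\xi_{x_i}-\xi_{x_j}),
\]
and extend $D$ linearly to the Grothendieck group. Then $D(M)$ is a
homogeneous polynomial of degree $\nu$. Its value at $(1,\dots,1)$ is
$\dim M\cdot\prod_{i<j}(j-i)$.

The gaps of the arc $I=[u,v]$ are $\gamma_u,\dots,\gamma_{v-1}$, and we
write $\deg_I$ for the total degree of a monomial in these variables. A
family of arcs is \emph{nested} if, for any two of its members, either
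their images in $\Z/p$ are disjoint or one lies in a translate of the
other. Every dissection is nested.

\begin{thm}\label{thm:newton}
The polynomial $D(L(x))$ has non-negative coefficients. Moreover:
\begin{enumerate}
\item[i)] each of its monomials satisfies $\deg_I\ge a(I)$ for every arc
$I$;
\item[ii)] for every nested family of arcs, one of its monomials
satisfies $\deg_I=a(I)$ for all $I$ in the family.
\end{enumerate}
\end{thm}

Up to a multiple of the total degree, every linear function of the
exponents is a non-negative combination of the $\deg_I$ for a nested
family. So Theorem \ref{thm:newton} says that the inequalities in i) cut
out the Newton polytope of $D(L(x))$ in the hyperplane of total degree
$\nu$.

\section{Gelfand--Tsetlin patterns and the proof}

\subsection{Patterns:}
Let $\G_n$ be the Grothendieck group of finite dimensional rational
$GL_n$-modules, tensored with $\R$. An element of $\G_n$ is
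\emph{effective} if it is a non-negative combination of classes of simple
modules.

A \emph{pattern} with top row $x$ is a sequence
$(x^0=x,x^1,\dots,x^{n-1})$ with $x^k\in X_{n-k}$ and
\[
x^{k-1}_i>x^k_i\ge x^{k-1}_{i+1}.
\]
There are $\dim V(x)$ such patterns. The \emph{content} of a pattern is
$B=(B_0,\dots,B_{n-1})$, where $B_k$ is the multiset of residues modulo
$p$ of the entries of $x^k$. Let $m_B$ be the linear function on $\G_n$
whose value on $V(x)$ is the number of patterns with top row $x$ and
content $B$.

\begin{lem}\label{lem:positive}
For every module $M$, the number $m_B(M)$ is a non-negative integer.
\end{lem}

\begin{proof}
By the linkage principle \cite[II.6]{Ja}, if $L(y)$ is a composition
factor of $V(x)$ then $x$ and $y$ have the same multiset of residues.
Hence the Weyl modules and the simple modules with a given multiset of
residues span the same subgroup of $\G_j$. The projection onto its span
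therefore takes classes of modules to classes of modules.

Restriction $\G_j\to\G_{j-1}$ also takes classes of modules to classes of
modules. By the classical branching rule for characters it sends $V(x)$
to the sum of the $V(y)$ with $x_i>y_i\ge x_{i+1}$. Now $m_B$ is obtained
by alternately projecting and restricting, and finally taking the
dimension of a $GL_1$-module.
\end{proof}

\subsection{Periodic systems:}
In this subsection $S=\{s_j\}$ is any non-empty $p$-periodic subset of
$\Z$, enumerated in increasing order, with $s_{j+r}=s_j+p$. Let
$\G_n(S)$ be the span of the $V(x)$ with all $x_i\in S$. It contains the
corresponding $L(x)$. For such $x$ we again write $x_i=s_{\bar x_i}$. We
write $B\subset S$ if all residues in $B$ are residues of elements of
$S$. In that case we regard $B_k$ as a multiset in $\Z/r$, by identifying
the residue of $s_j$ with $j$.

For linear functionals $\psi_0,\dots,\psi_k$ on $\R[t]$ put
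\[
\det(\psi_0,\dots,\psi_k)=\det\bigl(\psi_i(t^l)\bigr)_{0\le i,l\le k}.
\]
A sequence of functionals $\phi=(\phi_j)_{j\in\Z}$ defines a linear
function on $\G_n(S)$ by
\[
\langle\phi,V(x)\rangle=\det(\phi_{\bar x_n},\dots,\phi_{\bar x_1}).
\]
We call $\phi$ a \emph{periodic system} if there is a $\tau\in\R$ with
$\phi_{j+r}(f(t))=\phi_j(f(t+\tau))$ for all $j$ and $f$. Its \emph{solid
minors} are
\[
W_k(j)=\det(\phi_j,\dots,\phi_{j+k})\qquad(0\le k<n).
\]
They depend only on $j$ modulo $r$, since translation is unitriangular on
$\R[t]$. If they are all non-zero, put $W_{-1}=W_{-2}=1$ and
\[
w_k(j)=\frac{W_k(j)\,W_{k-2}(j+1)}{W_{k-1}(j)\,W_{k-1}(j+1)}.
\]

\begin{lem}\label{lem:expand}
If $\phi$ is a periodic system with non-zero solid minors then, for
$v\in\G_n(S)$,
\[
\langle\phi,v\rangle=\sum_{B\subset S}m_B(v)
\prod_{k=0}^{n-1}\prod_{j\in B_k}w_k(j).
\]
\end{lem}

\begin{proof}
Let $\psi^k_j$ be the unique combination of $\phi_j,\dots,\phi_{j+k}$
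which kills $1,\dots,t^{k-1}$ and takes the value $1$ on $t^k$. By
Cramer's rule, the coefficient of $\phi_{j+k}$ in it is
$W_{k-1}(j)/W_k(j)$. For $k<n-1$, the difference
$\psi^k_{j+1}-\psi^k_j$ kills $1,\dots,t^k$, and so is a multiple of
$\psi_j^{k+1}$. Comparing coefficients of $\phi_{j+k+1}$ gives
\begin{equation}\label{eq:diff}
\psi^k_{j+1}-\psi^k_j=w_{k+1}(j)\,\psi^{k+1}_j .
\end{equation}

For $y\in X_{n-k}$ let $A_k(y)$ be the determinant whose rows are the
values of $\psi^k_{y_{n-k}},\dots,\psi^k_{y_1}$ on $t^k,\dots,t^{n-1}$.
Its first column consists of ones. Subtract each row from the next and
use \eqref{eq:diff} to obtain
\[
A_k(y)=\sum_{z:\ y_i>z_i\ge y_{i+1}}A_{k+1}(z)\prod_i w_{k+1}(z_i).
\]
Also $A_{n-1}=1$ and
$\langle\phi,V(x)\rangle=A_0(\bar x)\prod_iw_0(\bar x_i)$. Thus
$\langle\phi,V(x)\rangle$ is a weighted sum over the patterns with top
row $\bar x$. The map $j\mapsto s_j$ identifies these with the patterns
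with top row $x$ and all entries in $S$. This proves the lemma for
$v=V(x)$, and hence in general.
\end{proof}

Let $\phi_j$ be evaluation at $\xi_{s_j}$, for positive values of the
gaps. The solid minors are then Vandermonde determinants. So $w_0=1$ and
$w_k(j)=\xi_{s_{j+k}}-\xi_{s_j}$ for $k\ge1$. We obtain the polynomial
identity
\begin{equation}\label{eq:D}
D(v)=\sum_{B\subset S}m_B(v)\prod_{k=1}^{n-1}\prod_{j\in B_k}
(\xi_{s_{j+k}}-\xi_{s_j})\qquad(v\in\G_n(S)).
\end{equation}
Taking $S=\Z$, we see that $D(v)$ has non-negative coefficients whenever
$v$ is effective. Setting all gaps equal to $1$ and dividing by
$\prod_{i<j}(j-i)=\prod_k k^{n-k}$ gives
\begin{equation}\label{eq:dim}
\dim v=\sum_{B\subset S}m_B(v)\prod_{k=1}^{n-1}\prod_{j\in B_k}
\frac{s_{j+k}-s_j}{k}\qquad(v\in\G_n(S)).
\end{equation}

\subsection{Translation functors:}\label{sec:translation}
From now until \S\ref{sec:proofmain}, all systems are taken with $S=\Z$,
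$s_j=j$ and $r=p$. Let $U$ be the real vector space with basis
$(u_b)_{b\in\Z}$. We identify $\G_n$ with $\bigwedge^nU$ by
$V(x)\mapsto u_{x_n}\wedge\dots\wedge u_{x_1}$. A sequence of functionals
is the same thing as a linear map $\phi:U\to\R[t]^*$. For $g\in GL(U)$ we
have $\langle\phi,gv\rangle=\langle\phi\circ g,v\rangle$.

For $b\in\Z/p$ define operators on $U$ by $F_bu_j=u_{j+1}$ and
$E_bu_{j+1}=u_j$ for $j\equiv b$, all other basis vectors being sent to
zero. They act on $\bigwedge^nU$ as derivations. We use two known facts.

\begin{enumerate}
\item[i)] (Brundan--Kleshchev \cite{BK}.) The operators $F_b$ and $E_b$
are induced by exact functors, namely summands of tensoring with the
natural module and with its dual. In particular they preserve effective
classes.

List the residues $b$ and $b+1$ occurring among $x_1,\dots,x_n$, in this
order, and repeatedly delete adjacent pairs $(b+1,b)$. If no $b+1$
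survives then $E_bL(x)=0$. Otherwise let $\tilde e_bx$ be obtained by
lowering by one the entry of $x$ corresponding to the first surviving
$b+1$. Then $L(\tilde e_bx)$ is the socle of $E_bL(x)$, and $L(x)$ is the
socle of $F_bL(\tilde e_bx)$.

\item[ii)] (Lascoux--Sch\"utzenberger, see \cite{LLT}.) On words in the
letters $0,\dots,m$, the operators $\tilde e_0,\dots,\tilde e_{m-1}$
given by the same rule preserve the Robinson--Schensted shape $\mu$. If
none of them can be applied to a word, then the letter $j$ occurs in it
exactly $\mu_{j+1}$ times.
\end{enumerate}

Fix $L=L(x)$ and an arc $I$ of positive length. Tensoring with a power of
the determinant, we may assume that $I=[0,m]$ with $0<m<p$. Grade $U$ by
giving $u_b$ \emph{height} $j$ if $b\equiv j\in I$, and height $0$ if $b$
is congruent to no element of $I$. This induces a grading of $\G_n$ in
which simple modules are homogeneous. From now on we use $E_b$ and $F_b$
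only for $0\le b<m$. They lower and raise the height by one.

Apply the operators $\tilde e_b$ with $0\le b<m$ to $x$ for as long as
possible, say $l$ times, and let $L^\circ$ be the resulting simple
module. By ii), $L^\circ$ has height $a(I)$, so $L$ has height $a(I)+l$.
By i), $L^\circ$ is a composition factor of a product of $l$ operators
$E_b$ applied to $L$. Likewise $L$ is a composition factor of a module
$M$ obtained by applying $l$ operators $F_b$ to $L^\circ$.

The $E_b$ and $F_b$ generate an action of $\mathfrak{sl}_{m+1}$, and the
class of $L^\circ$ is a highest weight vector. The submodule which it
generates is therefore concentrated in heights at least $a(I)$. So every
product of more than $l$ operators $E_b$ kills $M$. By exactness,
\begin{equation}\label{eq:kill}
\text{every product of more than $l$ operators $E_b$ kills $L$.}
\end{equation}
Put
\[
E=\sum_{b=0}^{m-1}(b+1)E_b,\qquad v=\frac{E^l}{l!}\,[L].
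\]
Then $v$ is effective of height $a(I)$, it contains $L^\circ$ with a
positive coefficient, and $Ev=0$.

\subsection{The leading term along an arc:}\label{sec:leading}
Set all the gaps of $I$ equal to $h>0$, and give the other gaps positive
values. Let $\ev$ be the system of evaluations at the points $\xi_b$, so
that $\langle\ev,M\rangle$ is the value of $D(M)$ for any module $M$. Let
$\eta_b$ be the value of $\xi_b$ at $h=0$, the other gaps being fixed.
Thus $\eta$ is constant on each translate of $I$. With $\partial=d/dt$,
define a periodic system $\phi$ by
\[
\phi_b(f)=\bigl((1+h\partial)^{j}f\bigr)(\eta_b),
\qquad j=\text{the height of }u_b.
\]

\begin{lem}\label{lem:leading}
Every monomial of $D(L)$ has $\deg_I\ge a(I)$. The sum of the terms with
$\deg_I=a(I)$ takes the value $\langle\phi,v\rangle$.
\end{lem}

\begin{proof}
Let $H\in GL(U)$ multiply vectors of height $j$ by $h^j$, and let
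$g=\exp E$. Then $gu_j=\sum_i\binom ji u_i$ for $j\in I$, and similarly
on the translates of $I$. Newton's forward difference formula reads
\[
f(\xi+jh)=\sum_i\binom ji h^i(\Delta^if)(\xi),
\qquad (\Delta f)(t)=\frac{f(t+h)-f(t)}h .
\]
It says that $\ev=\delta\circ H\circ g$, where
$\delta_b(f)=(\Delta^jf)(\xi_{b-j})$ if $u_b$ has height $j$. For fixed
$f$, the number $\delta_b(f)$ is a polynomial in $h$, with value
$\delta^0_b(f)=(\partial^jf)(\eta_b)$ at $h=0$.

By \eqref{eq:kill}, $g[L]$ is the sum of $v$ and terms of greater height.
Hence
\[
\langle\ev,L\rangle=\langle\delta,Hg[L]\rangle
=h^{a(I)}\langle\delta^0,v\rangle+O(h^{a(I)+1}).
\]
As $D(L)$ has non-negative coefficients, this proves the first claim.
Finally $gv=v$ and $\phi=\delta^0\circ H\circ g$, so
$h^{a(I)}\langle\delta^0,v\rangle=\langle\delta^0,Hgv\rangle
=\langle\phi,v\rangle$.
\end{proof}

Given real numbers $\omega=(\omega_b)_{b\in\Z/p}$, assign the weight
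$\omega_b$ to $\gamma_b$. Let $\val(M)$ be the least weight of a monomial
of $D(M)$. The following is the main step.

\begin{prop}\label{prop:key}
Suppose that $\omega$ takes a constant value $\kappa$ on the gaps of $I$,
and values at most $\kappa$ on the adjacent gaps $\gamma_{-1}$ and
$\gamma_m$. Then some monomial of $D(L)$ of least weight has
$\deg_I=a(I)$.
\end{prop}

\begin{proof}
Let $0<\epsilon<1$. Set the gaps of $I$ equal to $h=c\epsilon^\kappa$ and
put $\gamma_b=\epsilon^{\omega_b}$ for the other gaps. Here $0<c\le1$ is
a constant to be chosen in Step 2. The adjacent gaps, which coincide if
$m=p-1$, are at least $h/c$. For positive functions of $\epsilon$ we
write $A\asymp A'$ if $A/A'$ and $A'/A$ are bounded. Since coefficients
are non-negative,
\[
\langle\ev,M\rangle\asymp\epsilon^{\val(M)}
\]
for every non-zero module $M$. Lemmas \ref{lem:positive} and
\ref{lem:expand} give the following principle.

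\begin{enumerate}
\item[$(*)$] Suppose that the solid minors of a periodic system $\psi$
are positive and $\asymp$ those of $\ev$. Then $\langle\psi,M\rangle$ is
positive and $\asymp\langle\ev,M\rangle$ for every non-zero module $M$.
\end{enumerate}

\emph{Step 1: $\val(L^\circ)\le\val(L)$.} Let $0\le b<m$. The periodic
system $\ev\circ\exp F_b$ is obtained from $\ev$ by replacing $\ev_j$
with $\ev_j+\ev_{j+1}$ for all $j\equiv b$. By row operations, a solid
minor is unchanged unless its last index $j$ is congruent to $b$. In that
case it increases by the Vandermonde determinant in which $\xi_j$ is
replaced by $\xi_{j+1}$. As $\gamma_j=h\le\gamma_{j-1}$, we have
$\xi_{j+1}-\xi_i\le2(\xi_j-\xi_i)$ for $i<j$. So $(*)$ applies, and gives
\[
\langle\ev,F_bM\rangle\le\langle\ev,\exp(F_b)M\rangle
\asymp\langle\ev,M\rangle .
\]
Hence $\val(F_bM)\ge\val(M)$ whenever $F_bM\neq0$. Passing to a
composition factor cannot decrease $\val$ either. The claim follows,
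since $L$ is a composition factor of a product of operators $F_b$ applied
to $L^\circ$.

\emph{Step 2: for small $c$, the principle $(*)$ applies to $\phi$.} Let
$J$ be a set of $k+1\le n$ consecutive integers. Divide $J$ into
\emph{blocks}, the maximal subsets on which $\eta$ is constant. Each
block is either the intersection of $J$ with a translate of $I$, or a
single point outside these translates. For $i<j$ in $J$, put $c_{ij}=h$
if $i$ and $j$ lie in the same block, and $c_{ij}=\eta_j-\eta_i$
otherwise.

We have $\xi_j-\xi_i\asymp c_{ij}$. Indeed, if $i$ and $j$ lie in
different blocks and $[i,j]$ contains a gap of $I$, then it also contains
an adjacent gap, which is at least $h$. So the minor of $\ev$ on $J$ is
$\asymp\prod c_{ij}$.

Now consider the minor of $\phi$ on $J$. Suppose that a block has heights
$q,\dots,q+d-1$ and lies over the point $\eta$. Unitriangular row
operations turn its functionals into
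\[
f\mapsto\bigl((1+h\partial)^q(h\partial)^if\bigr)(\eta)
\qquad(0\le i<d).
\]
Every block other than the first has $q=0$. If the first block also has
$q=0$, then the minor is a confluent Vandermonde determinant. It equals
$\prod c_{ij}$ times a product of factorials.

In general, let $q,d,\eta$ refer to the first block. Let
$Q(t)=\prod(t-\eta_j)$, the product being over the $j\in J$ outside this
block. Compute the minor in the basis
\[
1,\ t,\ \dots,\ t^{k-d},\qquad Q(t)(t-\eta)^{i'}\quad(0\le i'<d).
\]
The functionals of the other blocks kill all multiples of $Q$, so the
matrix is block triangular. Substitute $t=\eta+hz$. We find that the
ratio of our minor to the same minor with $q$ replaced by $0$ is
\[
\det\Bigl(\frac1{i!}\,(1+\partial_z)^q\,\partial_z^{\,i}
\Bigl[z^{i'}\prod_j(1-\theta_jz)\Bigr]_{z=0}\Bigr)_{0\le i,i'<d},
\qquad\theta_j=\frac h{\eta_j-\eta}.
\]
This is a polynomial in the $\theta_j$ which depends only on $q,d,k$. At
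$\theta=0$ the matrix is unitriangular. Also $\eta_j-\eta\ge\gamma_m$, so
$0<\theta_j\le c$. There are finitely many triples $(q,d,k)$. We may
therefore choose $c$ so that all these ratios lie between $1/2$ and $2$.
This completes Step 2.

\emph{Step 3.} The class $v$ is effective and contains $L^\circ$. By
Steps 2 and 1, there is a constant $C>0$ with
\[
\langle\phi,v\rangle\ge C\epsilon^{\val(L^\circ)}\ge C\epsilon^{\val(L)} .
\]
Let $\epsilon\to0$ and apply Lemma \ref{lem:leading}. It follows that
some monomial of $D(L)$ with $\deg_I=a(I)$ has weight at most $\val(L)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:newton}:}
Non-negativity follows from \eqref{eq:D}, and i) from Lemma
\ref{lem:leading}. Arcs of length zero have $\deg_I=a(I)=0$ and may be
ignored.

We prove ii) by induction on the size of the family. For the empty family
it says that $D(L(x))\ne0$, which holds as $\dim L(x)>0$. In general, let
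$I$ be a minimal member of the family. Let $\omega_b$ be the number of
other members having $\gamma_b$ as a gap. By i) and induction, the
monomials of least weight are exactly those with $\deg_J=a(J)$ for all
members $J\ne I$.

If a gap of $J$ belongs to $I$ or is adjacent to $I$, then $J$ meets $I$
and so contains it. Hence $\omega$ satisfies the hypothesis of
Proposition \ref{prop:key}, which supplies the required monomial. \qed

\subsection{Proof of Theorem \ref{thm:main}:}\label{sec:proofmain}
We return to $S=\{x_1,\dots,x_n\}+p\Z$, and write $L=L(x)$. A content
$B\subset S$ determines $\nu$ \emph{windows} $J=[s_j,s_{j+k}]$, one for
each $k\ge1$ and $j\in B_k$. Put $k(J)=k$. Then \eqref{eq:dim} reads
\begin{equation}\label{eq:windows}
\dim L=\sum_{B\subset S}m_B(L)\prod_J\frac{|J|}{k(J)} .
\end{equation}

Fix a dissection $\T$. For $I\in\T$, let $N_I(B)$ be the number of
windows of $B$ contained in a translate of $I$. Any other window involves
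a gap which does not belong to $I$. So $N_I(B)$ is the least value of
$\deg_I$ on the monomials of the product indexed by $B$ in \eqref{eq:D}.
There is no cancellation in \eqref{eq:D}, and so Theorem
\ref{thm:newton} gives:
\begin{enumerate}
\item[a)] if $m_B(L)>0$ then $N_I(B)\ge a(I)$ for all $I\in\T$;
\item[b)] for some $B\subset S$ with $m_B(L)\ge1$ we have $N_I(B)=a(I)$
for all $I\in\T$.
\end{enumerate}
As $L$ is a quotient of $V(x)$, Lemma \ref{lem:positive} also gives:
\begin{enumerate}
\item[c)] $\sum_{B\subset S}m_B(L)\le\sum_{B\subset S}m_B(V(x))
=\dim V(\bar x)$.
\end{enumerate}

For a window $J$, let $\ell(J)$ be the length of the smallest member of
$\T$ containing a translate of $J$. If there is none, put $\ell(J)=p$.
Then $\ell(J)/p$ is the product of the ratios $|I|/|I^+|$ over all
$I\in\T$ containing a translate of $J$. Hence
\begin{equation}\label{eq:telescope}
\prod_J\frac{\ell(J)}r=\Bigl(\frac pr\Bigr)^\nu
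\prod_{I\in\T}\Bigl(\frac{|I|}{|I^+|}\Bigr)^{N_I(B)} .
\end{equation}

\emph{The upper bound.} If $k(J)=k$ then $|J|\le\ell(J)\lceil k/r\rceil$.
Therefore
\[
\frac{|J|}k\le\frac{\ell(J)}r\cdot\frac{n+k}k .
\]
Each $B$ has $n-k$ windows with $k(J)=k$, and
\[
\prod_{k=1}^{n-1}\Bigl(\frac{n+k}k\Bigr)^{n-k}
=\prod_{j=1}^{n-1}\binom{n+j}j\le\prod_{j=1}^{n-1}2^{n+j}=8^\nu .
\]
By a) and \eqref{eq:telescope}, every product which contributes to
\eqref{eq:windows} is at most $8^\nu\Psi_\T(x)$. By c) we get
$\dim L\le8^\nu\dim V(\bar x)\,\Psi_\T(x)$. This holds for every $\T$, as
required.

\emph{The lower bound.} We use the usual covering argument. Suppose that
$d$ positive numbers with sum $\sigma$ are arranged on a line or on a
circle. We claim that one of them has the property that every run of at
most $d$ consecutive terms containing it has average at least
$\sigma/2d$. If not, the runs with smaller average cover all the terms. A
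minimal subcover covers each term at most twice. This gives
$\sigma<2d\cdot\sigma/2d$, a contradiction.

Apply this to the $r$ differences $s_{j+1}-s_j$ on the circle, and choose
the root so that it omits the difference obtained. A window $J$ which is
not contained in a translate of the root involves this difference. So
$|J|/k(J)\ge p/2r$ if $k(J)\le r$. The same inequality holds if $k(J)>r$,
because $|J|\ge p\lfloor k(J)/r\rfloor$.

Next, cut each arc $I$ at a difference obtained by applying the claim to
the differences inside $I$, of which there are fewer than $r$. If $I$ is
the smallest arc containing a window $J$, then $J$ involves the
difference at which $I$ is cut. So $|J|/k(J)\ge|I|/2r$.

We have constructed a dissection $\T$ such that
$|J|/k(J)\ge\ell(J)/2r$ for all windows $J$. Keep only the term of
\eqref{eq:windows} provided by b). By \eqref{eq:telescope},
\[
\dim L\ge2^{-\nu}\Psi_\T(x)\ge2^{-\nu}\Psi(x),
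\]
which completes the proof. \qed

\begin{remark}\label{rem:greedy}
The minimum over $\T$ can be avoided at the cost of a worse constant. Let
$\T$ be obtained by always cutting at a largest difference, the choice of
the root included. Then $|J|/k(J)\ge\ell(J)/nr$ for all windows, and the
proof gives
\[
n^{-\nu}\,\Psi_\T(x)\le\dim L(x)\le8^\nu\dim V(\bar x)\,\Psi_\T(x).
\]
\end{remark}

\subsection{Proof of Theorem \ref{thm:lusztig}:}
Lusztig's formula has the form $\chi(x)=\sum_yc_{x,y}[V(y)]$, where $y$
runs over the orbit of $x$ under the affine Weyl group. The integers
$c_{x,y}$ are signed sums of values of Kazhdan--Lusztig polynomials. They
depend only on the facets containing $x/p$ and $y/p$, for the arrangement
of hyperplanes $z_i-z_j\in\Z$. For sufficiently large primes the formula
is correct for all restricted weights; see \cite{AJS,F} and, for
translation onto the walls, \cite[II.7]{Ja}.

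Choose such a prime $p'\ge p$, and a set $S'=\{s'_j\}\subset\Z$,
enumerated in increasing order, with $s'_{j+r}=s'_j+p'$. The bijection
$s_j\mapsto s'_j$ preserves the order and turns translation by $p$ into
translation by $p'$. It therefore preserves facets, orbits and restricted
weights. Let $x'$ be the image of $x$. Then the induced isomorphism
$\G_n(S)\cong\G_n(S')$ takes $\chi(x)$ to the class of the simple module
$L(x')$ in characteristic $p'$.

The bijection also preserves the functions $m_B$ for $B\subset S$,
dissections, the numbers $a(I)$ and $N_I(B)$, and $\bar x$. Hence the
$m_B(\chi(x))$ with $B\subset S$ are non-negative integers satisfying a),
b) and c). Formula \eqref{eq:windows} holds for $\chi(x)$ by
\eqref{eq:dim}. Nothing else about $L$ was used in deriving the two
bounds in \S\ref{sec:proofmain}, so they hold for $\chi(x)$. The last
assertion follows from the estimates for $\dim V(\bar x)$ in
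\S\ref{sec:statement}. \qed

\section{Examples}

\subsection{The lowest alcove:}
Suppose that $x_1-x_n<p$, so that $L(x)=V(x)$ and $\dim V(\bar x)=1$.
Take a dissection with root $[x_n,x_1]$. All its words are strictly
decreasing. So $a(I)$ is the number of pairs of entries of $x$ lying in
$I$, and
\[
\Psi_\T(x)=\prod_{i<j}\frac{|I_{ij}|}{n},
\]
where $I_{ij}$ is the smallest member of $\T$ containing $x_i$ and $x_j$.
This is a coarse form of Weyl's formula.

\subsection{The upper alcove for $GL_3$:}
Let $x=(A+B,B,0)$ with $A,B<p<A+B$, and put $c=A+B-p$. The residues of
$x$ are $c,B,0$. The arc $[0,c]$ has a decreasing word and $a=1$. The
arcs $[c,B]$ and $[B,p]$ have increasing words and $a=0$. One finds
$\Psi(x)=cp^2/27$. The true dimension is a difference of two Weyl
dimensions, and equals
\[
\tfrac12\,c\,\bigl(p^2+pc+2(p-A)(p-B)\bigr).
\]
This lies between $cp^2/2$ and $cp^2$.

\subsection{Multiples of $\rho$:}
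Let $x=c\,(n-1,\dots,1,0)$ with $0<c<p$, so that the highest weight is
$(c-1)\rho$. The size of $L(x)$ reflects the rational approximations to
$c/p$. Suppose that $qc=bp+\delta$, where $1\le q<n$, the integers $b$
and $q$ are coprime, and $0<|\delta|\le p/2n$.

The residues of the $x_i$ then form $q$ clusters, indexed by $i$ modulo
$q$. Let their sizes be $n_1,\dots,n_q$. The spacing inside a cluster is
$|\delta|$, and different clusters are at least $p/2q$ apart. The word of
a cluster is decreasing if $\delta>0$ and increasing if $\delta<0$. By
Remark \ref{rem:greedy}, up to factors bounded explicitly in terms of $n$
alone,
\[
\dim L(x)\asymp
\begin{cases}
p^\nu\,(\delta/p)^{\sum_j\binom{n_j}2}&\text{if }\delta>0,\\
p^\nu&\text{if }\delta<0.
\end{cases}
\]

\subsection{Sharpness:}\label{sec:sharp}
Let $p\ge n$. For the trivial module $\dim V(\bar x)=1$, so
$\dim L(x)/\Psi(x)\le8^\nu$.

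Now take the highest weight $(p-2)\rho$. Then $x_i\equiv i-n$, so the
word of the arc $[1-n,0]$ is increasing and $\Psi(x)\le(p/n)^\nu$. The
Steinberg module has dimension $p^\nu$. It is a composition factor of the
tensor product of $L(x)$ with the Weyl module of highest weight $\rho$,
which has dimension $2^\nu$. Hence $\dim L(x)/\Psi(x)\ge(n/2)^\nu$.

Thus both bounds $2^{-\nu}\le\dim L(x)/\Psi(x)\le(8n)^\nu$ for restricted
weights are optimal, apart from the values of the constants $2$ and $8$.

\end{document}
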